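\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\OPT{{\rm OPT}}
\def\NS{{\rm NS}}
\def\FP{{\rm FP}}
\def\LP{{\rm LP}}
\def\one{{\bf 1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Non-Signaling Proofs with a Constant Number of Provers are in PSPACE via Layered Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
One-round proof systems with any constant number $k\geq2$ of non-signaling provers and an inverse polynomial gap are shown to recognize exactly the languages in PSPACE. This was known for two provers, by a theorem of Ito. For three provers with completeness $2/3$ and soundness $1/3$, Holden and Kalai left open whether all of EXP can be recognized. To settle the question, the linear program for the non-signaling value is rewritten, without loss, as a hierarchy of nonnegative flows in which each layer sets the bottleneck for the next. A parallel approximation algorithm for every such hierarchy of constant depth is then synthesized one layer at a time. It also follows that refereed games with a constant number of rounds are in PSPACE. For negligible errors, the Holden--Kalai bound of $O(\sqrt{\log n})$ provers is raised to $O(\log n/\log\log n)$.
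\end{abstract}

\section{Introduction}
Many problems in coding and verification ask separated agents to act on private inputs so as to maximize a common payoff. Such problems are nonconvex. A standard way to bound them is to replace products of strategies by joint kernels with consistent marginals.

Consider $k$ agents, where agent $i$ receives a question $q_i$ from a finite set $\mathcal Q_i$ and returns an answer $a_i$ from a finite set $\mathcal A_i$. For a payoff $\omega(q,a)\geq0$, the relaxation is the linear program
\[
\boxed{\begin{array}{lll}
\NS\quad&\displaystyle\max_{\mu\geq0}&\displaystyle\sum_{q,a}\omega(q,a)\,\mu_{[k]}(q,a)\\[10pt]
&\mbox{s.t.}&\mu_\emptyset=1,\quad\displaystyle\sum_{a_i}\mu_S(q_S,a_S)=\mu_{S-i}(q_{S-i},a_{S-i})\quad\forall\, i\in S\subseteq[k].
\end{array}}
\]
Its feasible points are the \emph{non-signaling strategies}. In information theory, NS supplies finite blocklength converses \cite{matthews}, \cite{jk}. Its asymptotics for memoryless multiple access channels were studied in \cite{ff} and recently determined in \cite{yj}.

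Our concern is the complexity of NS when $\omega$ is arbitrary. In a $k$-prover one-round \emph{non-signaling proof system}, $\omega(q,a)$ is the probability that a polynomial-time verifier, on an input of length $n$, asks $q$ and accepts $a$. Inputs in the language must have $\OPT(\NS)$ at least a threshold called the completeness. Other inputs must have $\OPT(\NS)$ at most a smaller threshold called the soundness. Both thresholds are polynomial-time computable, and their difference is the gap. Since NS has size exponential in $n$, the language lies in EXP.

Ito, Kobayashi and Matsumoto \cite{ikm} showed that two provers suffice for PSPACE, and Ito \cite{ito} showed that two provers give nothing more. Kalai, Raz and Rothblum \cite{krr} showed that polynomially many provers give all of EXP. Between these extremes, the best result known to us is due to Holden and Kalai \cite{hk}: systems with $O(\sqrt{\log n})$ provers and negligible errors are in PSPACE. Their argument loses a factor $2^{O(k^2)}$ in the value, so it needs small errors. These cannot be arranged by parallel repetition, which fails for three non-signaling provers \cite{hy}. Accordingly, \cite{hk} explicitly leaves open the existence of a three-prover system for EXP with completeness $2/3$ and soundness $1/3$. We show that no such system exists unless ${\rm PSPACE}={\rm EXP}$. For every fixed $k\geq2$, systems with an inverse polynomial gap recognize exactly PSPACE (Corollary~\ref{cor:main}).

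Our approach resembles an idea of Jose and Kulkarni \cite{jk}, whose relaxation of Slepian-Wolf coding is an instance of NS with $k=3$. They read its dual variables as \emph{flows} arranged in levels, where the flows of one level form the bottleneck for the next. They use this structure to build bounds for three agents out of simpler subproblems. Their flows are signed, and their decomposition gives bounds on the optimal value. We obtain a hierarchy of the same kind which is nonnegative and exact, and we show that any nonnegative hierarchy of constant depth can be solved approximately in polylogarithmic parallel time. The latter extends the theorem of Luby and Nisan \cite{ln} on packing programs; see also Young \cite{young}, on whose algorithm \cite{ito} and \cite{hk} rely.

Two more results follow. First, the loss $2^{O(k^2)}$ of \cite{hk} is reduced to $k^{O(k)}$. Second, refereed games with any constant number of rounds are in PSPACE. For these games, Feige and Kilian \cite{fk} showed that one round gives PSPACE and polynomially many rounds give EXP. Gutoski and Wu \cite{gw} handled referees who finish with one player before addressing the other. To our knowledge the general constant-round case was open.

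Section~\ref{sec:framework} introduces layered programs and puts NS in that form. Section~\ref{sec:synth} gives the algorithm, and Section~\ref{sec:apps} derives the results on proof systems. Section~\ref{sec:disc} describes the limits of the method.

\subsection{Notation}
We write $[k]=\{1,\dots,k\}$, $S-i=S\setminus\{i\}$ and $q_S=(q_i)_{i\in S}$. The sets $\mathcal Q$ and $\mathcal A$ are the products of the $\mathcal Q_i$ and the $\mathcal A_i$. For a function $f_U(q_U,a_U)$ and $T\subseteq U$, let $f_U|_T=\sum_{a_{U\setminus T}}f_U$, which is a function of $(q_U,a_T)$. Inequalities between functions or vectors hold pointwise. The all-ones vector is $\one$, the coordinatewise product is $\circ$, and $\|u\|_\theta=(\sum_i|u_i|^\theta)^{1/\theta}$. For $u\in\mathbb R^m$ and $0<\theta\leq1$,
\begin{equation}\label{eq:norms}
\|u\|_1\leq\|u\|_\theta\leq m^{1/\theta-1}\|u\|_1.
\end{equation}

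Given a size $N\geq2$ and an accuracy $\epsilon\in(0,1/2]$, a computation is \emph{fast} if it takes parallel time ${\rm poly}(\log N,1/\epsilon)$ on ${\rm poly}(N)$ processors and can also be done sequentially in work space ${\rm poly}(\log N,1/\epsilon)$.

\section{A Flow Based Framework for Non-Signaling Games}\label{sec:framework}
\subsection{Layered Programs}
Call a matrix \emph{admissible} if it has at most $N$ rows and columns, has entries in $\{0,1,\dots,N\}$, and has no zero row or column. A \emph{layered program} of depth $D$ and size $N$ is
\[
\boxed{\begin{array}{lll}
\LP\quad&\max&x^{(D)}\\
&\mbox{s.t.}&0\leq x^{(0)}\leq1,\\
&&x^{(\ell)}\geq0,\quad C_\ell\, x^{(\ell)}\leq B_\ell\, x^{(\ell-1)},\quad\ell=1,\dots,D,
\end{array}}
\]
where $B_\ell$ and $C_\ell$ are admissible, $x^{(0)}$ and $x^{(D)}$ are scalars, and the other $x^{(\ell)}$ are vectors. A packing program has depth two, with the second layer recording the objective.

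\subsection{Upper and Lower Flows}
We split each equality of NS into two inequalities on different variables: an \emph{upper flow} $p_S(q_S,a_S)$ and a \emph{lower flow} $v_S(q_S,a_S)$. The two flows meet at $S=[k]$, where $v_{[k]}$ is another name for $p_{[k]}$. With $\Lambda=(2k)^k$ and $\tau>0$, consider
\[
\boxed{\begin{array}{lll}
\FP_\tau\quad&\displaystyle\max_{p,v\geq0}&\ip{\omega}{p_{[k]}}+\tau\Lambda\, v_\emptyset\\[4pt]
&\mbox{s.t.}&p_\emptyset=1,\quad p_S|_{S-i}\leq p_{S-i}\quad\forall\, i\in S\subseteq[k],\qquad({\rm F1})\\
&&v_{[k]}=p_{[k]},\quad v_{S-i}\leq v_S|_{S-i}\quad\forall\, i\in S\subseteq[k].\qquad({\rm F2})
\end{array}}
\]

\begin{theorem}[Exactness of the Flow Program]\label{thm:exact}
Every feasible point of $\FP_\tau$ has $v_\emptyset\leq1$ and
\begin{equation}\label{eq:repair}
\ip{\omega}{p_{[k]}}\leq\bigl(1+\Lambda(1-v_\emptyset)\bigr)\OPT(\NS).
\end{equation}
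If $\tau\geq\OPT(\NS)$, then $\OPT(\FP_\tau)=\OPT(\NS)+\tau\Lambda$.
\end{theorem}
\begin{IEEEproof}
Iterating (F1) and (F2) gives $p_U|_T\leq p_T$ and $v_T\leq v_U|_T$ for $T\subseteq U$. The case $U=[k]$ shows that $v_T\leq p_T$ for every $T$. Hence
\[
v_T\leq v_U|_T\leq p_U|_T\leq p_T.
\]
With $e_S=p_S-v_S$, this implies
\begin{equation}\label{eq:sandwich}
0\leq e_U|_T\leq e_T,\qquad 0\leq p_T-p_U|_T\leq e_T.
\end{equation}
Put $K=2k$ and $g_S=p_S+K^{k-|S|}e_S$. Then $g_{[k]}=p_{[k]}$ and $g_\emptyset=1+\Lambda(1-v_\emptyset)$.

Give each agent an extra answer $\bot$. For $b_S\in\prod_{i\in S}(\mathcal A_i\cup\{\bot\})$, let $T=\{i\in S:b_i\neq\bot\}$ and define
\[
\mu_S(q_S,b_S)=\sum_{U:\,T\subseteq U\subseteq S}(-1)^{|U\setminus T|}\,g_U|_T(q_U,b_T).
\]

We first check the marginals. Fix $i\in S$ and $b_{S-i}$, and let $T$ index the entries of $b_{S-i}$ other than $\bot$. The value $b_i=\bot$ contributes the sum displayed above. The values $b_i\in\mathcal A_i$ together contribute those of its terms with $i\in U$, with the opposite sign. So $\sum_{b_i}\mu_S=\mu_{S-i}$.

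It now suffices to check nonnegativity for $S=[k]$. If $T=[k]$, then $\mu_{[k]}=p_{[k]}\geq0$. Otherwise let $r=k-|T|\geq1$. The signs $(-1)^{|U\setminus T|}$ sum to zero, so we may subtract $p_T$ from each $g_U|_T$:
\[
\mu_{[k]}=\sum_{U\supseteq T}(-1)^{|U\setminus T|}\Bigl[K^{k-|U|}e_U|_T-(p_T-p_U|_T)\Bigr].
\]
The term $U=T$ equals $K^re_T$. By \eqref{eq:sandwich}, every other bracket has absolute value at most $K^{k-|U|}e_T$. Therefore
\[
\mu_{[k]}\geq\bigl(2K^r-(K+1)^r\bigr)e_T\geq0,
\]
because $(1+1/K)^r\leq e^{1/2}<2$.

Thus $\mu/g_\emptyset$ is a non-signaling strategy on the enlarged alphabets. Let each agent replace $\bot$ by a fixed answer. The result is feasible for NS and has payoff at least $\ip{\omega}{p_{[k]}}/g_\emptyset$, which proves \eqref{eq:repair}.

If $\tau\geq\OPT(\NS)$, then \eqref{eq:repair} gives $\ip{\omega}{p_{[k]}}\leq\OPT(\NS)+\tau\Lambda(1-v_\emptyset)$. Hence $\OPT(\FP_\tau)\leq\OPT(\NS)+\tau\Lambda$. Equality is attained by taking both $p$ and $v$ to be an optimal solution of NS.
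\end{IEEEproof}

\begin{remark}[Role of the Lower Flow]
Completing a deficient strategy to a non-signaling one is also the approach of \cite{ito}, \cite{lw} and \cite{hk}. The new ingredient is $v$. It measures the missing mass against an examiner who picks agents and questions adaptively. This makes the loss in \eqref{eq:repair} vanish as $v_\emptyset\to1$, at a rate independent of the alphabets.
\end{remark}

\begin{lemma}\label{lem:layers}
Let $k$ be fixed and $|\mathcal Q||\mathcal A|\leq N$. Let $\omega\neq0$ take values in $\{0,\dots,N\}$, and let $\tau\leq2N^2$ be a positive integer. Then $\FP_\tau$ can be written as a layered program of depth $2k+1$ and size $O(N^2)$.
\end{lemma}
\begin{IEEEproof}
For $1\leq j\leq k$, layer $j$ holds the $p_S$ with $|S|=j$, constrained by (F1). Layer $k+j$ holds the $v_S$ with $|S|=k-j$, constrained by (F2), and a scalar $t_j$. We impose $t_1\leq\ip{\omega}{p_{[k]}}$ and $t_j\leq t_{j-1}$ for $j>1$. The last layer is $x^{(2k+1)}\leq t_k+\tau\Lambda v_\emptyset$. No matrix has a zero row or column. Allowing $p_\emptyset=x^{(0)}\leq1$ does not change the optimum.
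\end{IEEEproof}

\subsection{Duality and Polars}
For $Y\subseteq\mathbb R_+^m$ and a nonnegative $m\times d$ matrix $M$, define the \emph{polar}
\[
Y^M=\{x\in\mathbb R_+^d:\ \ip{y}{Mx}\leq1\ \ \forall y\in Y\}.
\]
This is the preimage under $M$ of Fulkerson's antiblocker \cite{fulkerson}. Call a set \emph{$L$-bounded} if it is compact and convex, contains $e^{-L}\one$, and has all coordinates in $[0,e^L]$.

For a layered program, let $X_0=[0,1]$ and
\[
X_\ell=\{x\geq0:\ C_\ell x\leq B_\ell t\mbox{ for some }t\in X_{\ell-1}\}.
\]
Then $X_D=[0,\OPT(\LP)]$. The set of dual flows of layer $\ell$ is $Y_\ell=(X_{\ell-1})^{B_\ell^\top}$.

\begin{lemma}\label{lem:polar}
We have $X_\ell=(Y_\ell)^{C_\ell}$. Thus each set after the first in the chain $X_0,Y_1,X_1,\dots,Y_D,X_D$ is a polar of its predecessor. All of them are $L$-bounded for every $L\geq6D\ln N$.
\end{lemma}
\begin{IEEEproof}
Let $Y$ be $L'$-bounded and $M$ admissible. Testing against $y=e^{-L'}\one$ shows that all coordinates in $Y^M$ are at most $e^{L'}$. Also $\ip{y}{M\one}\leq N^3e^{L'}$ on $Y$. So $Y^M$ is $L$-bounded for every $L\geq L'+3\ln N$. Since $X_0$ is $0$-bounded, it remains to prove the identity, assuming inductively that $X_{\ell-1}$ is compact and convex.

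The inclusion $X_\ell\subseteq(Y_\ell)^{C_\ell}$ is immediate. Let $x\geq0$ lie outside $X_\ell$. Then $C_\ell x$ lies outside the closed convex set $Z=\{z:z\leq B_\ell t\mbox{ for some }t\in X_{\ell-1}\}$. Some $y$ therefore has $\ip{y}{C_\ell x}>\sup_{z\in Z}\ip{y}{z}\geq0$. Finiteness of the supremum forces $y\geq0$. Scale $y$ so that the supremum is at most $1$ and $\ip{y}{C_\ell x}>1$. Then $y\in Y_\ell$, and so $x\notin(Y_\ell)^{C_\ell}$.
\end{IEEEproof}

\section{From One Layer to Many Layers}\label{sec:synth}
Lemma~\ref{lem:polar} suggests looking for an optimization task that can be solved on $Y^M$ whenever it can be solved on $Y$. We use the following one. For a vector $c>0$ and $\theta\in[1/2,1]$, a \emph{solution of} ${\rm U}(X,c,\theta,\epsilon)$ is a strictly positive $x\in X$ with
\[
\|c\circ x\|_\theta\geq e^{-\epsilon}\max_{x'\in X}\|c\circ x'\|_\theta.
\]
For $\theta<1$, strict concavity forces near-optimal solutions to be close to one another. One solution on $Y$ can then guide a simultaneous update of all coordinates on $Y^M$.

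Let $\epsilon\leq1/2$ be a power of two, and let $\lambda$ be the least power of two with $\lambda\geq\log_2N$. For a positive integer $L$, set
\begin{equation}\label{eq:params}
\gamma=\frac{\epsilon}{128},\quad\eta=\frac\gamma\lambda,\quad\vartheta=1-\eta,\quad\alpha=\gamma^2\eta,\quad R=\frac{2L+2}{\alpha\gamma}.
\end{equation}
In dimension at most $N$, inequality \eqref{eq:norms} becomes
\begin{equation}\label{eq:close}
\|u\|_1\leq\|u\|_\vartheta\leq e^{2\gamma}\|u\|_1.
\end{equation}

\begin{lemma}[Stability of Dual Flows]\label{lem:stable}
Let $Y\subseteq\mathbb R_+^m$ be $L$-bounded, where $m\leq N$, and put $H(z)=\max_{y\in Y}\|z\circ y\|_\vartheta$. Let $z>0$, let $y$ solve ${\rm U}(Y,z,\vartheta,\alpha)$, and let $e^{-\alpha}z\leq z'\leq e^\alpha z$. Then
\[
\ln\frac{H(z')}{H(z)}\leq\frac{\ip{y}{z'-z}}{\ip{y}{z}}+14\alpha\gamma.
\]
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:synth}.
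\end{IEEEproof}

\subsection{Synthesizing a Solver for a Polar}
Let $M$ be admissible, and let $Y$ and $X=Y^M$ both be $L$-bounded. To solve ${\rm U}(X,c,\theta,\epsilon)$, start from $x=\one$ and repeat the following steps $R$ times.
\begin{enumerate}
\item Put $z=Mx$, which is strictly positive. Compute $\hat z$ with $|\ln(\hat z_i/z_i)|\leq\alpha/4$, and obtain a solution $y$ of ${\rm U}(Y,\hat z,\vartheta,\alpha/2)$. This $y$ also solves ${\rm U}(Y,z,\vartheta,\alpha)$.
\item Record the pair $(x,y)$ with the score $\psi=\|c\circ x\|_\theta/\ip{y}{z}$.
\item Define probability vectors $r,s$ and a direction $\Delta$ by
\[
r_j=\frac{(c_jx_j)^\theta}{\|c\circ x\|_\theta^\theta},\qquad s_j=\frac{x_j(M^\top y)_j}{\ip{y}{z}},\qquad\Delta_j=\max\Bigl\{-1,\,1-\frac{s_j}{r_j}\Bigr\}.
\]
\item Compute multiples $\hat\Delta_j\in[-1,1]$ of $\gamma$ with $|\hat\Delta_j-\Delta_j|\leq\gamma$. Replace each $x_j$ by $x_je^{\alpha\hat\Delta_j}$.
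\end{enumerate}
At the end, select a recorded pair whose score is within a factor $e^{2\gamma}$ of the largest. For this pair, choose a multiple $\beta$ of $\gamma$ with $3\gamma\leq\beta-\ln\ip{y}{Mx}\leq5\gamma$, and return $e^{-\beta}x$.

\begin{proposition}\label{prop:polar}
The returned vector solves ${\rm U}(X,c,\theta,\epsilon)$.
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:synth}.
\end{IEEEproof}

\begin{remark}[Origin of the Update]
The truncated multiplicative step follows Allen-Zhu and Orecchia \cite{azo}, who used it for explicit packing programs. Power utilities on such programs are treated in \cite{dfo}, and smoothing a maximum by regularization is due to Nesterov \cite{nesterov}. The point of Proposition~\ref{prop:polar} is that it accesses $Y$ only through the same task that it solves for $X$, so it can be iterated.
\end{remark}

\begin{theorem}[Parallel Approximation of Layered Programs]\label{thm:layered}
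For every fixed $D$, there is a fast computation which, given a layered program of depth $D$ and size $N$, returns a number in $[e^{-\epsilon}\OPT(\LP),\,\OPT(\LP)]$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:synth}.
\end{IEEEproof}

\section{From Layered Programs to Proof Systems}\label{sec:apps}
\subsection{A Constant Number of Provers}
\begin{theorem}[Approximation of the Non-Signaling Value]\label{thm:ns}
Fix $k$. Let $|\mathcal Q||\mathcal A|\leq N$, and let $\omega$ take values in $\{0,\dots,N\}$. There is a fast computation of $\OPT(\NS)$ to within a factor $1\pm\epsilon$.
\end{theorem}
\begin{IEEEproof}
The case $\omega=0$ is trivial. Otherwise $1\leq\OPT(\NS)\leq N^2$. For each power of two $\tau\in[1,2N^2]$, apply Lemma~\ref{lem:layers} and Theorem~\ref{thm:layered} to $\FP_\tau$ with accuracy $\epsilon/(8\Lambda+8)$. Subtract $\tau\Lambda$ from the result and call the difference $\nu_\tau$. By Theorem~\ref{thm:exact},
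\[
|\nu_\tau-\OPT(\NS)|\leq\epsilon\tau/8\qquad\mbox{whenever }\tau\geq\OPT(\NS).
\]
Return $\nu_\tau$ for the largest $\tau$ with $\nu_\tau\geq3\tau/8$. The least power of two that is at least $\OPT(\NS)$ passes this test. So the selected $\tau$ is at least $\OPT(\NS)$, and the displayed bound applies to it. It follows that $\OPT(\NS)\geq\tau/4$, and the error is at most $\epsilon\,\OPT(\NS)/2$.
\end{IEEEproof}

\begin{corollary}[Constantly Many Provers Give PSPACE]\label{cor:main}
Fix $k\geq2$. A language has a $k$-prover one-round non-signaling proof system with gap at least $1/{\rm poly}(n)$ if and only if it belongs to PSPACE.
\end{corollary}
\begin{IEEEproof}
Scale $\omega(q,a)$ to be the number of coin strings on which the verifier asks $q$ and accepts $a$. Theorem~\ref{thm:ns} applies with $N=2^{{\rm poly}(n)}$ and $\epsilon$ equal to a third of the gap. It decides the language in work space ${\rm poly}(n)$, each entry of $\omega$ being recomputed in polynomial space when needed.

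Conversely, every language in PSPACE has a two-prover one-round non-signaling proof system with completeness $1$ and exponentially small soundness \cite{ikm}. The verifier can ignore the other provers.
\end{IEEEproof}

\subsection{A Growing Number of Provers}
In this subsection $0\leq\omega(q,a)\leq\pi(q)$, where $\pi$ is the distribution of the questions. A function $\nu(q,a)\geq0$ is \emph{sub-non-signaling} \cite{lw} if, for every $S\subseteq[k]$, there are probability distributions $\sigma_S(q_S,\cdot)$ with $\nu|_S\leq\sigma_S$. Let $\OPT({\rm SNS})$ be the maximum of $\ip{\omega}{\nu}$ over such $\nu$.

Holden and Kalai show that $\OPT({\rm SNS})\geq1-2^{-c_1k^2}$ implies $\OPT(\NS)\geq2^{-c_2k^2}$, for absolute constants $c_1,c_2$. They reach $k^{-3k}$ under an additional bound on the missing mass at every question. Theorem~\ref{thm:exact} gives a stronger conclusion without that assumption.

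\begin{proposition}\label{prop:sub}
If $\OPT({\rm SNS})\geq1-\delta$, then $\OPT(\NS)\geq(1-k2^k\delta)/(1+(2k)^k)$.
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:apps}.
\end{IEEEproof}

We combine this with \cite[Theorem 1.4]{hk}. That theorem concerns polynomial-time verifiers whose verdict is a function of the questions and answers. It states that $\OPT({\rm SNS})$ can be approximated to additive error $\epsilon$ in space ${\rm poly}(n,2^k,1/\epsilon)$.

\begin{corollary}[Improvement on the Holden--Kalai Bound]
Suppose a language has a system of this kind with $k=O(\log n)$ provers, completeness at least $1-1/(k2^{k+2})$ and soundness below $1/(2+2(2k)^k)$. Then it is in PSPACE. In particular, systems with $O(\log n/\log\log n)$ provers and negligible errors recognize only languages in PSPACE.
\end{corollary}
\begin{IEEEproof}
Let $\delta=1/(k2^{k+1})$. Inputs in the language have $\OPT({\rm SNS})\geq\OPT(\NS)\geq1-\delta/2$. By Proposition~\ref{prop:sub}, other inputs have $\OPT({\rm SNS})<1-\delta$. The quoted theorem separates the two cases in polynomial space. For the last claim, note that $(2k)^k\leq{\rm poly}(n)$ when $k=O(\log n/\log\log n)$.
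\end{IEEEproof}

\subsection{Refereed Games}
In a $k$-round \emph{refereed game} \cite{fk}, a polynomial-time referee with private coins interacts with two competing players. In each round it sends each player a private question and receives a private answer. It then accepts or rejects. The value of the game is the acceptance probability when the first player maximizes it and the second minimizes it. Completeness, soundness and gap are defined from this value as before.

\begin{corollary}[Constantly Many Rounds Give PSPACE]\label{cor:rg}
Fix $k\geq1$. A language has a $k$-round refereed game with gap at least $1/{\rm poly}(n)$ if and only if it belongs to PSPACE.
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:apps}.
\end{IEEEproof}

\subsection{Illustrative Example: Slepian-Wolf Coding}
In the program LPSW of \cite{jk}, the three questions are the source values $s_1,s_2$ and the decoder input $y$. The answers are the encoder outputs $x_1,x_2$ and the estimate $\hat s$. The lifted variables $W,T,U,V$ of that paper are $\mu_{\{1,2,3\}},\mu_{\{1,2\}},\mu_{\{1,3\}},\mu_{\{2,3\}}$.

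Suppose the source probabilities are multiples of $1/N$, with $N\geq|\mathcal Q||\mathcal A|$, and put
\[
\omega=N\,P(s_1,s_2)\,\mathbb I\{y=(x_1,x_2)\}\,\mathbb I\{\hat s=(s_1,s_2)\}.
\]
Summing first over $\hat s$ shows that $\sum P(s_1,s_2)\mathbb I\{y=(x_1,x_2)\}W=1$ at every feasible point. Hence $1-\OPT({\rm LPSW})=\OPT(\NS)/N$. Theorem~\ref{thm:ns} therefore evaluates the best upper bound on the success probability available in that framework, to relative error $\epsilon$. The source need not be memoryless or symmetric.

\section{Discussion}\label{sec:disc}
The degree of the polynomials in Theorem~\ref{thm:layered} grows exponentially with $D$. Some growth is to be expected. The proof of Corollary~\ref{cor:rg} turns a game with polynomially many rounds into a layered program whose depth is polylogarithmic in its size, and such games capture EXP \cite{fk}. An algorithm using space ${\rm poly}(D,\log N,1/\epsilon)$ would thus imply ${\rm PSPACE}={\rm EXP}$.

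For this reason Corollary~\ref{cor:main} is confined to fixed $k$. We do not determine the power of a slowly growing number of provers with constant errors. We also note that the algorithm returns the value of the program and does not produce a near-optimal strategy.

\section{Conclusion}
The non-signaling program for $k$ agents is equivalent to a nonnegative hierarchy of flows of depth $2k+1$. Hierarchies of constant depth can be solved approximately in parallel by passing a single optimization task through successive polars. Consequently, neither a constant number of non-signaling provers nor a constant number of rounds with competing players leads beyond PSPACE.

\appendices
\section{Proofs for Section~\ref{sec:synth}}\label{app:synth}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:stable}]
Let $y'$ attain $H(z')$. Put $u=z\circ y/H(z)$ and $u'=z\circ y'/H(z)$. We have $\|z\circ y'\|_\vartheta\geq e^{-\alpha}H(z')\geq e^{-2\alpha}H(z)$. Together with the convexity of $Y$, this gives
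\begin{equation}\label{eq:uu}
e^{-\alpha}\leq\|u\|_\vartheta\leq1,\qquad e^{-2\alpha}\leq\|u'\|_\vartheta\leq1,\qquad\|(u+u')/2\|_\vartheta\leq1.
\end{equation}
In particular, all coordinates of $u$ and $u'$ lie in $[0,1]$.

Let $a,b\in[0,1]$, not both zero. For $t$ strictly between them, the second derivative of $t^\vartheta$ is $-\vartheta\eta t^{-1-\eta}\leq-\eta/(2(a+b))$. Hence
\[
\Bigl(\frac{a+b}2\Bigr)^\vartheta-\frac{a^\vartheta+b^\vartheta}2\geq\frac\eta{16}\,\frac{(a-b)^2}{a+b}.
\]
Apply this to $(u_i,u_i')$ and sum over $i$. By \eqref{eq:uu}, the left side sums to at most $2\alpha$. Since $\|u+u'\|_1\leq2$, the Cauchy--Schwarz inequality yields
\[
\|u-u'\|_1^2\leq2\sum_i\frac{(u_i-u'_i)^2}{u_i+u'_i}\leq\frac{64\alpha}\eta=64\gamma^2.
\]

Define probability vectors $w=u/\|u\|_1$ and $w'_i=(u'_i)^\vartheta/\|u'\|_\vartheta^\vartheta$. Then $w\geq u$ and $w'\geq u'$. By \eqref{eq:close} and \eqref{eq:uu},
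\[
\|w-u\|_1=1-\|u\|_1\leq2\gamma+\alpha,\qquad\|w'-u'\|_1=1-\|u'\|_1\leq2\gamma+2\alpha.
\]
Therefore $\|w-w'\|_1\leq12\gamma+3\alpha\leq13\gamma$.

By the power mean inequality,
\[
\frac{H(z')}{H(z)}\leq\frac{\|z'\circ y'\|_\vartheta}{\|z\circ y'\|_\vartheta}=\Bigl(\sum_iw'_i(z'_i/z_i)^\vartheta\Bigr)^{1/\vartheta}\leq\sum_iw'_i\frac{z'_i}{z_i}.
\]
Now use $\ln t\leq t-1$ and $|z_i'/z_i-1|\leq e^\alpha-1\leq14\alpha/13$ to get
\[
\ln\frac{H(z')}{H(z)}\leq\sum_iw_i\Bigl(\frac{z'_i}{z_i}-1\Bigr)+14\alpha\gamma.
\]
The last sum equals $\ip{y}{z'-z}/\ip{y}{z}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:polar}]
Let $f(x)=\max_{y\in Y}\ip{y}{Mx}$, so that $X=\{x\geq0:f(x)\leq1\}$. By \eqref{eq:close},
\begin{equation}\label{eq:fH}
f(x)\leq H(Mx)\leq e^{2\gamma}f(x).
\end{equation}
Each recorded pair satisfies $f(x)\leq H(z)\leq e^\alpha\|z\circ y\|_\vartheta\leq e^{3\gamma}\ip{y}{z}$. So the returned vector lies in $X$.

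Let $x^*$ maximize $\|c\circ x\|_\theta$ over $X$, with value $\psi^*>0$. It suffices to show that some score exceeds $e^{-40\gamma}\psi^*$. The returned vector then has value at least $e^{-47\gamma}\psi^*\geq e^{-\epsilon}\psi^*$.

Suppose instead that every score is at most $e^{-40\gamma}\psi^*$. Define the probability vector $r^*_j=(c_jx^*_j/\psi^*)^\theta$ and the potential
\[
\Phi(x)=\sum_jr^*_j\ln x_j-\ln H(Mx).
\]
By \eqref{eq:fH}, $x/H(Mx)\in X$ for every $x>0$. Since $X$ is $L$-bounded, $\Phi(x)\leq L$. Also $f(\one)\leq e^L$, so $\Phi(\one)\geq-L-1$. We show that each iteration raises $\Phi$ by at least $\alpha\gamma$. This is a contradiction, because $R\alpha\gamma=2L+2$.

Consider the first term of $\Phi$. Jensen's inequality and $\ip{y}{Mx^*}\leq1$ give
\begin{align*}
\sum_jr_j^*\frac{s_j}{r_j}&=\Bigl(\frac{\|c\circ x\|_\theta}{\psi^*}\Bigr)^\theta\sum_js_j\Bigl(\frac{x^*_j}{x_j}\Bigr)^\theta
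\leq\Bigl(\frac{\|c\circ x\|_\theta}{\psi^*}\cdot\frac{\ip{y}{Mx^*}}{\ip{y}{z}}\Bigr)^\theta\\
&\leq(\psi/\psi^*)^\theta\leq e^{-20\gamma}\leq1-18\gamma.
\end{align*}
The last two steps use $\theta\geq1/2$ and $\gamma\leq1/100$. Since $\hat\Delta_j\geq1-s_j/r_j-\gamma$, the first term increases by $\alpha\sum_jr^*_j\hat\Delta_j\geq17\alpha\gamma$.

For the second term, note that $s_j\Delta_j\leq r_j-s_j$. This is clear if $\Delta_j=-1$, and otherwise it is equivalent to $(r_j-s_j)^2\geq0$. Summing gives $\sum_js_j\Delta_j\leq0$. Let $x'$ be the updated vector and $z'=Mx'$. Then $e^{-\alpha}z\leq z'\leq e^\alpha z$, and
\[
\frac{\ip{y}{z'-z}}{\ip{y}{z}}=\sum_js_j\bigl(e^{\alpha\hat\Delta_j}-1\bigr)\leq\alpha\sum_js_j\hat\Delta_j+\alpha^2\leq2\alpha\gamma.
\]
By Lemma~\ref{lem:stable}, $\ln H(Mx)$ increases by at most $16\alpha\gamma$. So $\Phi$ increases by at least $\alpha\gamma$.
\end{IEEEproof}

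\begin{IEEEproof}[Proof of Theorem~\ref{thm:layered}]
Take $L=6D\lambda$. The task U on $X_0=[0,1]$ is always solved by the number $1$. Applying Proposition~\ref{prop:polar} recursively along the chain of Lemma~\ref{lem:polar} solves ${\rm U}(X_D,1,1,\epsilon_0)$, where $\epsilon_0$ is a power of two in $(\epsilon/4,\epsilon/2]$. Since $X_D=[0,\OPT(\LP)]$, rounding this solution down slightly gives the required number.

\emph{Number of iterations.} By \eqref{eq:params}, the accuracies at successive levels of the recursion satisfy $\epsilon_{j+1}=\epsilon_j^3/(2^{22}\lambda)$. With $\xi_j=2^{11}\lambda/\epsilon_j$, we have $\xi_{j+1}\leq\xi_j^3$. A call at level $j$ makes at most $D\xi_j^4$ iterations, and there are $2D$ levels. For fixed $D$, the total number of iterations is therefore $O(\xi_0^{2\cdot9^D})$, and every $1/\epsilon_j$ is ${\rm poly}(\log N,1/\epsilon)$.

\emph{Precision.} Store $x$, $\hat z$ and all returned vectors through their coordinatewise logarithms. The numbers $\ln x_j$ are multiples of $\alpha\gamma$ of magnitude at most $\alpha R$. Take the $\ln\hat z_i$ to be multiples of $\alpha/4$; their magnitude is at most $\alpha R+2\ln N+1$. As $X$ is $L$-bounded, $|\ln f(x)|\leq\alpha R+L$, and so $|\beta|\leq\alpha R+L+1$. All stored logarithms are thus exact dyadic rationals of magnitude ${\rm poly}(\log N,1/\epsilon)$.

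The quantities $z_i$, $\ip{y}{z}$, $\psi$ and $s_j/r_j$ are formed from the stored vectors by sums, products, quotients and powers, without subtraction. The procedure needs them only to relative accuracy $\Omega(\alpha)$. For $s_j/r_j$ this is because $\Delta_j$ is constant once $s_j/r_j\geq2$. Hence arithmetic on $b={\rm poly}(\log N,1/\epsilon)$ bits meets every tolerance in the procedure.

\emph{Resources.} Apart from its recursive call, an iteration consists of a constant number of stages. A stage computes ${\rm poly}(N)$ numbers. Each is either a sum of at most $N$ earlier numbers, or is obtained from a constant number of earlier numbers in time ${\rm poly}(b)$. A stage therefore takes parallel time ${\rm poly}(b,\log N)$. For the space bound, recompute each number depth first whenever it is needed, as in \cite{borodin}. This stores ${\rm poly}(b,\log N)$ bits per stage. The number of stages is ${\rm poly}(\log N,1/\epsilon)$, so the computation is fast.
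\end{IEEEproof}

\section{Proofs for Section~\ref{sec:apps}}\label{app:apps}
\begin{IEEEproof}[Proof of Proposition~\ref{prop:sub}]
Let $\nu$ be sub-non-signaling with $\ip{\omega}{\nu}\geq1-\delta$. Put $\delta_q=1-\sum_a\nu(q,a)$, so that $\sum_q\pi(q)\delta_q\leq\delta$. For $i\in U\subseteq[k]$ and $S\subseteq[k]$, define
\[
\rho_{U,i}=\min\Bigl\{1,\frac{\sigma_{U-i}}{\sigma_U|_{U-i}}\Bigr\},\qquad p_S=\sigma_S\prod_{U\subseteq S}\prod_{j\in U}\rho_{U,j},
\]
with $\rho_{U,i}=1$ where the denominator vanishes. Note that $\rho_{U,i}$ depends only on $(q_U,a_{U-i})$.

To verify (F1), discard all factors $\rho$ in $p_S$ except $\rho_{S,i}$ and those with $U\subseteq S-i$. None of the retained factors depends on $a_i$, so
\[
p_S|_{S-i}\leq\sigma_S|_{S-i}\;\rho_{S,i}\prod_{U\subseteq S-i}\prod_{j\in U}\rho_{U,j}\leq p_{S-i}.
\]

Now fix $q$ and $i\in U$, and let $T=U-i$. Since $\nu|_T\leq\sigma_U|_T$ and $\nu|_T\leq\sigma_T$,
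\[
\sum_a\nu\,(1-\rho_{U,i})\leq\sum_{a_T}\max\{0,\,\sigma_U|_T-\sigma_T\}\leq\sum_{a_T}(\sigma_U|_T-\nu|_T)=\delta_q.
\]
There are $k2^{k-1}$ pairs $(U,i)$, and $p_{[k]}\geq\nu\bigl(1-\sum_{U,i}(1-\rho_{U,i})\bigr)$. Using $\omega\leq\pi$, we get
\[
\ip{\omega}{p_{[k]}}\geq1-\delta-k2^{k-1}\delta\geq1-k2^k\delta.
\]
Finally, apply \eqref{eq:repair} with $v_S=0$ for all $S\neq[k]$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:rg}]
One round suffices for PSPACE \cite{fk}. For the other direction we use the sequence form of Koller, Megiddo and von Stengel \cite{kms}.

A history of one player is a list $h=(q_1,a_1,\dots,q_j,a_j)$. A strategy of that player corresponds to a \emph{plan}: functions $p_j\geq0$ with $p_0=1$ and $\sum_ap_j(h,q,a)=p_{j-1}(h)$ for all $h,q$. Here $p_j(h)$ is the product of the conditional probabilities of the answers in $h$.

For complete histories $h,h'$ of the two players, let $\omega(h,h')$ count the coin strings on which the referee, given these answers, asks these questions and accepts. If the referee tosses $m$ coins, the acceptance probability under plans $p,p'$ is $2^{-m}\sum_{h,h'}\omega(h,h')p_k(h)p'_k(h')$.

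To avoid zero rows and columns, let $E$ be $2^n$ times the number of pairs $(h,h')$, and put $\omega'=E\omega+1$. Plans take values in $[0,1]$. So the max-min value for $\omega'$, divided by $E2^m$, is within $2^{-n}$ of the value of the game.

For a fixed plan $p$, backward induction computes the minimum over $p'$ as $v_0$, where
\[
v_k(h')=\sum_h\omega'(h,h')p_k(h),\qquad v_{j-1}(h')=\sum_q\min_av_j(h',q,a).
\]
These expressions are monotone in $p_k$. Moreover, any $p\geq0$ satisfying the plan equations with $\leq$ in place of equality is dominated by a plan: for $j=1,\dots,k$ in turn, add the deficit to a fixed answer. The max-min value for $\omega'$ is therefore the maximum of $v_0$ over nonnegative variables with $p_0\leq1$ and
\begin{align*}
\sum_ap_j(h,q,a)&\leq p_{j-1}(h),& v_k(h')&\leq\sum_h\omega'(h,h')p_k(h),\\
w_j(h',q)&\leq v_j(h',q,a),& v_{j-1}(h')&\leq\sum_qw_j(h',q).
\end{align*}
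With the layers ordered as $p_1,\dots,p_k,v_k,w_k,v_{k-1},\dots,w_1,v_0$, this is a layered program of depth $3k+1$ and size $2^{{\rm poly}(n)}$. Its entries are computable in polynomial space. Theorem~\ref{thm:layered}, with $\epsilon$ equal to a quarter of the gap, decides the language in polynomial space for all large $n$.
\end{IEEEproof}

\end{document}
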